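\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.5cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\K}{{\mathbb K}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\calS}{{\mathcal S}}
\newcommand{\calL}{{\mathcal L}}
\newcommand{\calM}{{\mathcal M}}
\newcommand{\eu}[2]{\langle #1,#2\rangle}
\newcommand{\dd}{{\rm d}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}

\title{Wreath products and Galois groups of Schubert problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Galois groups of Schubert problems on Grassmannians are exactly the
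iterated wreath products of symmetric groups acting on subsets of a fixed size.
This holds over every algebraically closed field.
In particular, every Schubert problem of lines or of planes in projective space has the full
symmetric group as its Galois group, as does every Schubert problem whose Galois group is doubly
transitive.
We view the solutions as subrepresentations of a general representation of a quiver.
The Jordan--H\"older factors of a solution give a tower of block systems, and a study of the
solutions that ramify over a common divisor gives a transposition at each level of the tower.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Introduction}

A \emph{Schubert problem} on the Grassmannian $\Gr(k,n)$ asks for the $k$-planes in $\K^n$ that
have prescribed positions relative to several general flags.
Throughout, $\K$ is an algebraically closed field of any characteristic, and the number of
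solutions is assumed to be finite and positive.
The Galois group of the problem records how the solutions are permuted as the flags vary.

An instructive example is due to Derksen and Vakil~\cite{Va}.
Take four general $d$-planes $L_1,\dots,L_4$ in $\K^{2d}$, and ask for the $2c$-planes that meet
each of them in dimension $c$.
In $\K^{2d}=L_1\oplus L_2$, the subspaces $L_3$ and $L_4$ are the graphs of isomorphisms
$\varphi,\psi\colon L_1\to L_2$.
The solutions are the subspaces $U\oplus\varphi(U)$, where $U$ is spanned by $c$ of the $d$
eigenlines of $\varphi^{-1}\psi$.
The Galois group is the symmetric group $\calS_d$ acting on the $c$-element subsets of
$\{1,\dots,d\}$, a permutation group that we denote by $\calS_{d,c}$.
The case $d=2$, $c=1$ is the problem of the two transversals to four lines in $\P^3$.

The study of Galois groups in enumerative geometry goes back to Jordan~\cite{Jo} and was revived
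by Harris~\cite{Ha}.
For Schubert problems, Vakil~\cite{Va} used degenerations to show that many of these groups contain
the alternating group, and Leykin and Sottile~\cite{LS} found full symmetric groups in numerical
computations.
Brooks, Mart\'in del Campo, and Sottile~\cite{BMS1,BMS2} proved that the group contains the
alternating group for all problems of lines, that is, on $\Gr(2,n)$.
Sottile and White~\cite{SW} proved double transitivity on $\Gr(3,n)$, and also for
\emph{special} problems, in which every condition asks that the $k$-plane meet a subspace
nontrivially.
The groups that do not contain the alternating group have been listed for $\Gr(4,8)$
in~\cite{SW} and for $\Gr(4,9)$ in~\cite{MSW}.
Each is $\calS_{4,2}$ or a wreath product of two symmetric groups.
Sottile, Williams, and Ying~\cite{SWY} constructed infinite families of problems whose groups embed in
wreath products.

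Several questions remained, and are discussed in~\cite{MSW} and in the survey~\cite{SY}.
It was conjectured that the group is the full symmetric group for problems of lines, and
more generally whenever it is doubly transitive.
The \emph{inverse Galois problem} for Schubert calculus asks which permutation groups occur at all.
We prove both conjectures and solve the inverse problem for Grassmannians: the two constructions seen
in the data of~\cite{MSW} account for everything.
For permutation groups $G'$ on $\Omega'$ and $G$ on $\Omega$, let $G'\wr G=(G')^{\Omega}\rtimes G$
act on $\Omega'\times\Omega$ in the usual way.

\begin{theorem}\label{T:main}
 Fix $k\geq 1$.
 A permutation group is the Galois group of a Schubert problem on $\Gr(k,n)$ for some $n$ if and only
 if it is isomorphic, as a permutation group, to
 \[
    \calS_{d_r,c_r}\wr\cdots\wr\calS_{d_2,c_2}\wr\calS_{d_1,c_1}\,,
 \]
 where $r\geq0$, $\;0<c_i<d_i$ for each $i$, and $c_1+\cdots+c_r\leq k/2$.
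\end{theorem}

A Schubert problem is \emph{simple} if all but at most two of its conditions have codimension one.
The groups of simple problems were known to contain the alternating group (see~\cite{SY}).

\begin{corollary}\label{C:main}
 The Galois group of a Schubert problem on $\Gr(k,n)$ is the full symmetric group on its solutions in
 each of the following cases.
 \begin{enumerate}
  \item $\min(k,n{-}k)\leq 3$. This includes all problems of lines and of planes in projective space.
  \item The group is doubly transitive.
  \item The problem is special.
  \item The problem is simple.
 \end{enumerate}
\end{corollary}

We work with the description of Schubert problems by subrepresentations of quiver representations,
as in Derksen, Schofield, and Weyman~\cite{DSW}.
From that subject we take Schofield's theory of general representations~\cite{Sch2,CB} and the
stable decomposition of Derksen and Weyman~\cite{DW}, which embeds the Galois group in a wreath product.
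To show that it is the whole wreath product, we follow Harris~\cite{Ha} in obtaining transpositions from
instances with exactly one double solution.
The difficulty is that several double solutions may be forced to appear together, as they do in the
example above when $1<c<d{-}1$.
The main new step, Lemma~\ref{L:two}, shows that any two such solutions contain a common
subrepresentation which is responsible for the ramification.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}

\subsection{Representations of star quivers}
A \emph{star quiver} has a central vertex $0$ and several arms, each of which is a path directed
towards $0$.
A representation $A$ has a vector space $A_p$ at each vertex $p$ and a linear map
$A_a\colon A_p\to A_q$ for each arrow $a\colon p\to q$.
The representations with dimension vector $\alpha$ form a vector space $X_\alpha$, on which
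$\GL_\alpha:=\prod_p\GL(\alpha_p)$ acts by change of basis.
We omit the indices $p$ and $a$ in matrix formulas.

The spaces $\Hom(A,B)$ and $\Ext(A,B)$ are the kernel and cokernel of
\[
  \partial_{A,B}\ \colon\ \bigoplus_p\Hom(A_p,B_p)\ \longrightarrow\
  \bigoplus_{a\colon p\to q}\Hom(A_p,B_q)\,,\qquad f\ \longmapsto\ Bf-fA\,.
\]
If $A$ and $B$ have dimensions $\beta$ and $\gamma$, then $\dim\Hom(A,B)-\dim\Ext(A,B)$ equals
\[
   \eu{A}{B}\ =\ \eu{\beta}{\gamma}\ :=\ \sum_p\beta_p\gamma_p-\sum_{a\colon p\to q}\beta_p\gamma_q\,.
\]
There are no higher extension groups, so $\Ext(A,B)$ surjects onto $\Ext(A_1,B_1)$ for every
subrepresentation $A_1$ of $A$ and quotient $B_1$ of $B$.
Let $\ext(\beta,\gamma)$ be the dimension of $\Ext(A,B)$ for a general pair $(A,B)$.
Write $A\perp B$ if $\Hom(A,B)=\Ext(A,B)=0$, and $\beta\perp\gamma$ if this holds for a general pair.
Taking direct sums shows that this relation is additive in each argument.

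For $\alpha=\beta+\gamma$, set
\[
  W_{\beta,\gamma}\ :=\ \{(E,A)\mid E\in X_\alpha,\ A\subset E
       \mbox{ is a subrepresentation of dimension }\beta\}\,.
\]
This is a vector bundle over a product of Grassmannians.
It is smooth and irreducible of dimension $\dim X_\alpha+\eu{\beta}{\gamma}$, and the projection
$\pi\colon W_{\beta,\gamma}\to X_\alpha$ is projective.
We write $W$ and $X$ when the dimension vectors are understood.
In a basis adapted to $A$,
\begin{equation}\label{Eq:two}
   E\ =\ \begin{pmatrix}A&\xi\\0&B\end{pmatrix},\qquad B=E/A\,,
\end{equation}
and the three blocks are unconstrained.
Thus $(A,B)$ is a general pair when $(E,A)$ is a general point of $W$.
The graph of a family of linear maps $\varphi\colon A\to B$ is a subrepresentation of $E$ exactly when
\begin{equation}\label{Eq:graph}
   \partial_{A,B}(\varphi)\ =\ \varphi\,\xi\,\varphi\,,
\end{equation}
and then it is isomorphic to $A+\xi\varphi$, with quotient $B-\varphi\xi$.
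The differential of $\pi$ at $(E,A)$ has kernel $\Hom(A,B)$ and cokernel
$\Ext(A,B)$; see~\cite[\S3]{Sch2}.

\subsection{Pairs of subrepresentations}
Let $\delta\neq0$ be a dimension vector for which $\kappa:=\beta-\delta$ and $\epsilon:=\gamma-\delta$ are
nonnegative.
Define
\begin{align*}
  Z_\delta\ &:=\ \{(E,A,A')\in W\times_XW \mid \dim (A\cap A')=\kappa\}\,,\\
  T_\delta\ &:=\ \{(E,A,f)\mid (E,A)\in W,\ f\in\Hom(A,E/A)\mbox{ has image of dimension }\delta\}\,.
\end{align*}
Sorting pairs of solutions by their relative position is the method of~\cite{SW}, and sorting
homomorphisms by rank is that of~\cite{Sch2}.

\begin{lemma}\label{L:pairs}
 Both $Z_\delta$ and $T_\delta$ are irreducible of dimension
 $\dim X+2\eu{\beta}{\gamma}-\eu{\kappa}{\epsilon}$.
 If $(E,A,f)\in T_\delta$, then $(E,A,A)$ lies in the closure of $Z_\delta$.
\end{lemma}

\begin{proof}
 Split the space at each vertex into four summands, of dimensions $\kappa,\delta,\delta,\epsilon$.
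 Let $A$ be the sum of the first two and $A'$ the sum of the first and third.
 Let $f$ kill the first summand and identify the second with the third.
 Every point of $Z_\delta$ or $T_\delta$ may be moved by $\GL_\alpha$ to one with these $A,A'$ or $A,f$.
 The condition on $E$ is then that
 \begin{equation}\label{Eq:four}
   E\ =\ \begin{pmatrix}K&u&u'&w\\0&C&z&v'\\0&0&C'&v\\0&0&0&D\end{pmatrix},
 \end{equation}
 with $z=0$ for $Z_\delta$ and with $C=C'$ for $T_\delta$.
 The stabilizer in $\GL_\alpha$ consists of the invertible matrices of the same shape.
 So each variety is a vector bundle over a homogeneous space, and each of the seven block equations
 adds $\eu{x}{y}$ to $\dim X$, where $x$ and $y$ are the dimensions of its column and row.
 The total is
 $2\eu{\kappa}{\delta}+2\eu{\delta}{\delta}+2\eu{\delta}{\epsilon}+\eu{\kappa}{\epsilon}
   =2\eu{\beta}{\gamma}-\eu{\kappa}{\epsilon}$.

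 Given a point of $T_\delta$, form $E_t$ by setting $C'=C+tz$.
 The vectors $(x,y,ty,0)$ form a subrepresentation $A'_t$ of $E_t$.
 For $t\neq0$ we have $(E_t,A,A'_t)\in Z_\delta$, and $t=0$ gives $(E,A,A)$.
\end{proof}

The next statement is due to Schofield~\cite{Sch2}, and to Crawley-Boevey~\cite{CB} in positive
characteristic.
It follows quickly from Lemma~\ref{L:pairs}.

\begin{proposition}\label{P:sub}
 A general representation of dimension $\beta+\gamma$ has a subrepresentation of dimension $\beta$ if and
 only if $\ext(\beta,\gamma)=0$.
 In that case every representation of dimension $\beta+\gamma$ has one, and $\eu{\beta}{\gamma}\geq0$.
\end{proposition}

\begin{proof}
 If $\ext(\beta,\gamma)=0$, then $\pi$ is smooth somewhere, hence dominant.
 Suppose that $\pi$ is dominant.
 Then it is surjective, with general fiber of dimension $\eu{\beta}{\gamma}\geq0$.
 Let $h$ be the general value of $\dim\Hom(A,B)$; we must show that $h\leq\eu{\beta}{\gamma}$.
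 If $h>0$, some $T_\delta$ dominates $W$ and has dimension $\dim W+h$.
 By Lemma~\ref{L:pairs}, $Z_\delta$ dominates $X$, and so
 $\dim W+h=\dim Z_\delta\leq\dim X+2\eu{\beta}{\gamma}$, as required.
\end{proof}

\subsection{Galois groups of Schubert problems}\label{S:Schubert}
By Proposition~\ref{P:sub}, $\pi$ is dominant and generically finite exactly when $\beta\perp\gamma$, and then it is
separable.
Let $N(\beta,\gamma)$ be its degree and $G(\beta,\gamma)$ the Galois group of the normal closure of
$\K(W)/\K(X)$.
We call the subrepresentations of dimension $\beta$ in $E\in X$ the \emph{solutions} in $E$.
The group $G(\beta,\gamma)$ permutes transitively the solutions in the \emph{generic representation}, which is the
tautological point of $X$ over an algebraic closure of $\K(X)$.

A Schubert condition on $H\in\Gr(k,n)$ may be written as $\dim (H\cap F_j)\geq b_j$ for a partial flag
$F_1\subset\cdots\subset F_\ell\subset\K^n$, where $b_j$ and $\dim F_j-b_j$ are weakly increasing sequences in
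$[0,k]$ and $[0,n{-}k]$, respectively.
These inequalities are equalities on a dense open subset of the Schubert variety.
Given a Schubert problem, take a star quiver with one arm for each condition.
Let $\alpha$ and $\beta$ have entries $\dim F_j$ and $b_j$ along that arm, and entries $n$ and $k$ at the
center.
Set $\gamma:=\alpha-\beta$.

A general $E\in X_\alpha$ has injective maps and defines a general tuple of flags in $E_0$.
By Kleiman's theorem on the dimension of general translates~\cite{Kl}, which holds in all characteristics,
each solution $H$ of the Schubert problem satisfies the inequalities with equality.
Hence $A\mapsto A_0$ is a bijection from the solutions in $E$ to those of the Schubert problem, and
$\beta\perp\gamma$.
Since $\K(X_\alpha)$ is purely transcendental over the function field of the space of flags, the Galois group of the
Schubert problem is $G(\beta,\gamma)$.

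\subsection{A criterion for transpositions}
Suppose that $\beta\perp\gamma$.
A solution $A\subset E$ is \emph{critical} if $\Hom(A,E/A)\neq0$, that is, if it is a multiple point of
$\pi^{-1}(E)$.
As $W$ is irreducible, the points with infinite fiber have codimension at least two in $X$.
Over their complement $X^\circ$ the map $\pi$ is finite and flat.
A \emph{branch divisor} is an irreducible hypersurface in $X$ whose points have critical solutions.
It is \emph{ordinary} if its general point has exactly one critical solution, and that solution has multiplicity two.
The following argument is standard.

\begin{proposition}\label{P:criterion}
 If $N(\beta,\gamma)>1$, then a branch divisor exists.
 If some branch divisor is ordinary, then $G(\beta,\gamma)$ contains a transposition.
 If all are ordinary, then $G(\beta,\gamma)$ is the full symmetric group.
\end{proposition}

\begin{proof}
 Over the strict henselization of the local ring of a divisor, $W$ splits into connected normal schemes, one
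 for each point of the geometric fiber, of degree equal to the multiplicity of that point.
 These multiplicities are therefore the sizes of the orbits of the inertia group.
 For an ordinary branch divisor, the inertia group is thus generated by a transposition.

 Multiplying $E$ by a nonzero scalar does not change its subrepresentations, so $\pi$ descends to the projective space
 $\P(X)$, with the same Galois and inertia groups.
 The normal subgroup generated by all inertia groups defines a normal cover of $\P(X)$ that is unramified in
 codimension one.
 This cover is \'etale by purity of the branch locus, and trivial because $\P(X)$ is simply
 connected~\cite[X.3.1, XI.1.1]{SGA}.
 So the inertia groups generate $G(\beta,\gamma)$.
 Finally, a transitive group generated by transpositions is the full symmetric group.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
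\section{Wreath products}

\subsection{Stable sequences}
Following King~\cite{Ki}, a representation $M$ is \emph{$\gamma$-semistable} if $\eu{M}{\gamma}=0$ and
$\eu{M'}{\gamma}\geq0$ for all $M'\subset M$.
These representations form an abelian category closed under extensions, with the usual kernels and cokernels.
The \emph{subobjects} of $M$ in this category are its subrepresentations $M'$ with $\eu{M'}{\gamma}=0$.
The simple objects are called \emph{$\gamma$-stable}, and the \emph{factors} of $M$ are its Jordan--H\"older
factors in this category.
Stability and semistability are open conditions.
If $M\perp B$ for some $B$ of dimension $\gamma$, then $\Ext(M',B)=0$ for all $M'\subset M$.
It follows that $M$ is semistable and that $S\perp B$ for each factor $S$ of $M$.

A dimension vector $s$ is \emph{stable} if it is the dimension of a stable representation $S$.
As $\Hom(S,S)=\K$, we have $\eu{s}{s}\leq1$.
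Call $s$ and $S$ \emph{real} if $\eu{s}{s}=1$.
Then $\Ext(S,S)=0$, so $S$ has an open orbit and is the only stable representation of dimension $s$.
Otherwise call them \emph{imaginary}.
Then no orbit is dense, so two general representations of dimension $s$ are not isomorphic.

\begin{definition}
 A \emph{stable sequence} for $(\beta,\gamma)$ is an expression $\beta=c_1s_1+\cdots+c_rs_r$, with positive
 integers $c_i$ and distinct $\gamma$-stable dimension vectors $s_i$, such that $s_i\perp\gamma$ for all $i$,
 $\;s_i\perp s_j$ for $i<j$, and $s_i\perp s_i$ whenever $s_i$ is imaginary and $c_i>1$.
 We set $\mu_i:=c_1s_1+\cdots+c_is_i$.
\end{definition}

This is the stable decomposition of Derksen and Weyman~\cite{DW}.
We include a proof of the properties that we need, valid in every characteristic.

\begin{lemma}\label{L:sequence}
 If $\beta\perp\gamma$, then a stable sequence exists.
 For any stable sequence, a general representation of dimension $\mu_i$ is an extension of a general representation of
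 dimension $c_is_i$ by a general subrepresentation of dimension $\mu_{i-1}$.
 A general representation of dimension $c_is_i$ is a direct sum of $c_i$ stable representations of dimension $s_i$,
 which are pairwise non-isomorphic if $s_i$ is imaginary.
\end{lemma}

\begin{proof}
 Call a list of stable dimension vectors \emph{shortest} if no such list with fewer terms has the same sum.
 We claim that the factors of a general representation whose dimension is the sum of a shortest list have the
 dimensions in that list.
 Let $M$ be a direct sum of stable representations with the listed dimensions.
 Having a filtration with quotients of given dimensions is a closed condition, so $M$ has a filtration of the same type as a
 Jordan--H\"older filtration of the general representation.
 This is a chain of subobjects of $M$, with at least as many steps as the list has terms.
 So it is a Jordan--H\"older filtration of $M$, which proves the claim.

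 Take a shortest list with sum $\beta$, in which the distinct vectors $s_1,\dots,s_r$ occur $c_1,\dots,c_r$ times.
 The claim and $\beta\perp\gamma$ give $s_i\perp\gamma$.
 Every sublist is also shortest.
 Hence a general representation of dimension $s_1+\cdots+s_r$ has a subrepresentation whose dimension is one of the
 $s_i$, say $s_1$, and so $\sum_{j>1}\eu{s_1}{s_j}\geq0$.
 There are no nonzero maps between non-isomorphic stable representations, so each term of this sum equals
 $-\ext(s_1,s_j)$.
 Thus $s_1\perp s_j$ for $j>1$, and we continue with $s_2,\dots,s_r$.
 If $s_i$ is imaginary and $c_i>1$, the same argument for the sublist $(s_i,s_i)$ gives $s_i\perp s_i$.

 The second assertion follows from $\mu_{i-1}\perp c_is_i$.
 For the third, if $s_i$ is the dimension of a real $S$, then $S^{\oplus c_i}$ has an open orbit.
 If $s_i$ is imaginary, use induction on $c_i$ and $s_i\perp(c_i{-}1)s_i$.
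\end{proof}

The shape of the quiver enters through the next lemma.

\begin{lemma}\label{L:star}
 An imaginary vector $s$ has central entry at least $2$ and is nonzero on at least three arms.
 If $s_i$ and $s_j$ are imaginary members of a stable sequence with $i<j$, then $\eu{s_j}{s_i}<0$.
\end{lemma}

\begin{proof}
 Let $x$ be an integer vector.
 If its entries along an arm, read towards the center, are $x_1,\dots,x_\ell$, let $e$ be the sum of the squares of
 the successive differences of $0,x_1,\dots,x_\ell,x_0$.
 Then
 \[
    \eu{x}{x}\ =\ x_0^2+\frac12\sum_{\rm arms}(e-x_0^2)\,.
 \]
 For $x\neq0$ this is positive if $x_0\in\{0,1\}$, or if $x$ vanishes on all but two arms.
 This proves the first assertion.

 We have $\eu{s_i}{s_j}=0$, and $\eu{s_j}{s_i}\leq0$ as there are no nonzero homomorphisms.
 Suppose that $\eu{s_j}{s_i}=0$.
 Choose positive integers $a,b$ such that $x=as_i-bs_j$ has $x_0=0$.
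 Then $\eu{x}{x}=a^2\eu{s_i}{s_i}+b^2\eu{s_j}{s_j}\leq0$, which forces $x=0$ and
 $\eu{s_i}{s_i}=\eu{s_j}{s_j}=0$.
 So $s_i\perp s_i$ and $s_j\perp s_j$.
 By Lemma~\ref{L:sequence}, the factors of a general representation of dimension $as_i=bs_j$ all have dimension
 $s_i$, and also all have dimension $s_j$.
 This contradicts $s_i\neq s_j$.
\end{proof}

\subsection{The Galois group of a stable sequence}
Everything else rests on the following lemma, whose proof occupies Section~\ref{S:critical}.

\begin{lemma}\label{L:key}
 Suppose that $(\beta,\gamma)$ has a stable sequence whose last vector $s=s_r$ is imaginary, with $c_r=1$.
 Then $G(s,\gamma)$ is the full symmetric group.
 If $N(s,\gamma)>1$, then $G(\beta,\gamma)$ contains a transposition.
\end{lemma}

Assuming it for now, we compute the Galois group of every problem.

\begin{theorem}\label{T:formula}
 Let $c_1s_1+\cdots+c_rs_r$ be a stable sequence for $(\beta,\gamma)$.
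 For each imaginary $s_i$, set $\gamma_i:=\alpha-\mu_{i-1}-s_i$ and $d_i:=N(s_i,\gamma_i)$.
 Then $c_i\leq d_i$, and $G(\beta,\gamma)$ is the iterated wreath product of the groups $\calS_{d_i,c_i}$ for
 imaginary $s_i$, with indices decreasing from left to right.
\end{theorem}

\begin{proof}
 Let $E$ be the generic representation of dimension $\alpha$ and $\Gamma$ the absolute Galois group of
 $\K(X_\alpha)$.
 Let $\Omega_i$ be the set of subrepresentations of $E$ of dimension $\mu_i$.
 Since $\mu_i\perp\alpha-\mu_i$, this is a single finite $\Gamma$-orbit, and each of its members is a general
 representation.
 Let $G_i$ be the group that $\Gamma$ induces on $\Omega_i$.
 Then $G_0$ is trivial and $G_r=G(\beta,\gamma)$.

 By Lemma~\ref{L:sequence}, each $A\in\Omega_i$ contains some $M\in\Omega_{i-1}$ such that $A/M$ is a direct sum of stable
 representations of dimension $s_i$.
 The factors of any $M'\in\Omega_{i-1}$ have dimensions among $s_1,\dots,s_{i-1}$, so $\Hom(M',A/M)=0$.
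 Thus $M$ is unique, and $A\mapsto M$ is an equivariant surjection $\Omega_i\to\Omega_{i-1}$.

 Suppose that $s_i$ is real.
 If $A,A'\in\Omega_i$ lie over the same $M$, then $A'/M\cong A/M$.
 As $\Hom(A,E/A)=0$, the natural map $A'/M\to E/A$ vanishes, and $A'=A$.
 So $G_i=G_{i-1}$.

 Suppose that $s_i$ is imaginary.
 For $j\leq i$ we have $s_j\perp\gamma_i-\gamma$.
 A general representation of dimension $s_j$ is therefore $(\gamma_i{-}\gamma)$-semistable as well as $\gamma$-stable,
 and so it is $\gamma_i$-stable.
 Hence $c_1s_1+\cdots+c_{i-1}s_{i-1}+s_i$ is a stable sequence for $(\mu_{i-1}+s_i,\gamma_i)$, and
 Lemma~\ref{L:key} applies to it.
 Let $\Sigma$ be the set of subrepresentations of $E$ of dimension $\mu_{i-1}+s_i$.
 As before, it is partitioned into blocks $\Sigma_M$ indexed by $M\in\Omega_{i-1}$.
 The block $\Sigma_M$ is the set of subrepresentations of dimension $s_i$ in $E/M$.

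 The stabilizer of $M$ in $\Gamma$ is the absolute Galois group of $\K(W_{\mu_{i-1},\,s_i+\gamma_i})$.
 After trivializing the quotient bundles on an open set, the map $(E,M)\mapsto E/M$ makes this field a purely transcendental
 extension of $\K(X_{s_i+\gamma_i})$.
 So the stabilizer acts on $\Sigma_M$ as $G(s_i,\gamma_i)$, which is $\calS_{d_i}$ by Lemma~\ref{L:key}.
 If $d_i>1$, the same lemma gives an element of $\Gamma$ acting on $\Sigma$ as a transposition, necessarily
 of two members of one block.
 Its conjugates give all transpositions within all blocks.
 Therefore $\Gamma$ acts on $\Sigma$ as $\calS_{d_i}\wr G_{i-1}$, and this is also true if $d_i=1$.

 If $A\in\Omega_i$ lies over $M$, then $A/M$ is a direct sum of $c_i$ pairwise non-isomorphic stable representations.
 So $A$ contains exactly $c_i$ members of $\Sigma_M$, and is their sum.
 This embeds $\Omega_i$ equivariantly in the set of $c_i$-element subsets of the blocks.
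 The group $\calS_{d_i}\wr G_{i-1}$ is transitive on that set, so the embedding is a bijection, and
 $G_i=\calS_{d_i,c_i}\wr G_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
 Given a Schubert problem on $\Gr(k,n)$, apply Theorem~\ref{T:formula} and discard the factors with $c_i=d_i$,
 which act on a single point.
 By Lemma~\ref{L:star}, $k=\beta_0$ is at least twice the sum of the remaining $c_i$.

 For the converse, we nest $r$ copies of the example from the Introduction, in the manner of the composition of
 Schubert problems in~\cite{SWY}.
 The case $r=0$ is clear.
 Take $4r$ arms of length one, grouped into levels $l=1,\dots,r$ of four arms each, and define dimension
 vectors $s_i$ and $t_i$ by
 \[
  \begin{array}{c|cccc}
       &\mbox{center}&\mbox{level }l<i&\mbox{level }i&\mbox{level }l>i\\\hline
    s_i& 2 &(0,0,2,2)&(1,1,1,1)&(0,0,0,0)\\
    t_i& 2 &(0,0,2,2)&(1,1,1,1)&(2,2,2,2)
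  \end{array}
 \]
 Set $\beta:=\sum c_is_i$ and $\gamma:=\sum(d_i-c_i)t_i$.
 For this quiver, $\eu{x}{y}=x_0y_0-\sum_{p\neq0}x_p(y_0-y_p)$.
 So $\eu{s_i}{s_j}=0$ for $i\leq j$, and $\eu{s_i}{t_j}=0$ for all $i,j$.
 In each of these cases, a homomorphism between general representations is determined by a map $\K^2\to\K^2$.
 That map kills two distinct lines if $i<j$, and has image in two distinct lines if $i>j$.
 If $i=j$, it sends four distinct lines into four distinct lines with a different cross ratio.
 It is zero in every case.
 Thus $s_i\perp s_j$ for $i\leq j$ and $s_i\perp t_j$ for all $i,j$.
 In particular $\beta\perp\gamma$, and $(\beta,\gamma)$ comes from a Schubert problem on $\Gr(2\sum c_i,2\sum d_i)$.

 Let $y\neq0$ be the dimension of a subobject of a general representation of dimension $s_i$.
 The numbers $\eu{y}{t_l}$ are nonnegative and $\eu{y}{\gamma}=0$, so they all vanish.
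 For $l\leq i$ this says that the entries of $y$ at level $l$ sum to $2y_0$.
 Taking $l=i$ forces $y_0=2$, and then $y=s_i$.
 So $s_i$ is stable and imaginary, and $\sum c_is_i$ is a stable sequence.

 It remains to count the subrepresentations of dimension $s_i$ in a general representation of dimension
 $\alpha-\mu_{i-1}$.
 At each level $l<i$, the last two subspaces have codimension $d_l-c_l$.
 The intersection $V$ of all these has dimension $2d_i+m$, where $m:=2\sum_{j>i}d_j$.
 We are counting the $2$-planes in $V$ that meet the four subspaces at level $i$, whose codimensions are
 $d_i{+}m,\ d_i{+}m,\ d_i,\ d_i$.
 The first two meet $V$ in $d_i$-planes, and every such $2$-plane lies in their direct sum.
 We are left with four general $d_i$-planes in $\K^{2d_i}$, so the count is $d_i$.
 Theorem~\ref{T:formula} now gives the required group, with $k=2\sum c_i$.

 To increase $k$ by one, use the same partitions on $\Gr(k{+}1,n{+}1)$ and add the condition that $H$ contain a
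 given one-dimensional subspace.
 Dividing by that subspace recovers the original problem, so the Galois group is unchanged.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:main}]
 Part (1) follows from Theorem~\ref{T:main} and the duality of $\Gr(k,n)$ with $\Gr(n{-}k,n)$.
 For (2), a wreath product with two nontrivial factors is imprimitive, and $\calS_{d,c}$ is doubly transitive only for
 $c=1$ or $c=d-1$.
 For (3) and (4), it suffices to show that a stable sequence has at most one imaginary vector, and that its coefficient
 is $1$.

 In a special problem each arm is a single vertex $p$, with $\beta_p=1$.
 By Lemma~\ref{L:star}, the imaginary vectors have coefficient $1$ and are supported on disjoint sets of arms.
 Suppose that $x$ precedes $y$ among them, and that $x$ is supported on $m$ arms.
 Then $0=\eu{x}{y}=y_0(x_0-m)$, so $\eu{x}{x}=x_0^2-m(x_0-1)=x_0>0$, a contradiction.

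 In a simple problem, each condition of codimension one gives an arm that is a single vertex $p$, with $\beta_p=1$ and
 $\alpha_p=n-k$.
 A permutation of these arms preserves $\beta$, $\gamma$, and $\eu{\cdot}{\cdot}$.
 It permutes the $s_i$, which are the dimensions of the factors of a general representation of dimension $\beta$.
 By Lemma~\ref{L:star} the form $\eu{\cdot}{\cdot}$ determines the order of the imaginary $s_i$, so each is fixed.
 By the same lemma each is nonzero on one of these arms, and hence on all of them.
 As $\beta_p=1$, their coefficients sum to at most $1$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Critical solutions}\label{S:critical}

Let $\beta\perp\gamma$.
The nonzero polynomial $\theta(A,B):=\det\partial_{A,B}$ on $X_\beta\times X_\gamma$ is Schofield's
semi-invariant~\cite{Sch1}; Belkale~\cite{Be} used its analog for intersections of Schubert varieties.
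A solution $A\subset E$ is critical exactly when $\theta(A,E/A)=0$.
By~\eqref{Eq:two}, the irreducible components $R$ of the critical locus in $W$ are hypersurfaces, and they
correspond to the irreducible components $\Theta$ of $\{\theta=0\}$.
If $E$ is a general point of a branch divisor and $A$ is any critical solution in $E$, then $(E,A)$ is a general point
of a component $R$ that maps onto that divisor.

We will twice use the following observation.
If the closure of $Z_\delta$ has a point over $X^\circ$, then $Z_\delta$ is generically finite over its image, and
$\dim Z_\delta\leq\dim X$.
Suppose that equality holds.
Then $Z_\delta$ dominates $X$, and hence $W$.
So every representation of dimension $\beta$ has a subrepresentation of dimension $\kappa$, and every one of
dimension $\gamma$ has a subrepresentation of dimension $\delta$.
Lemma~\ref{L:pairs}, Proposition~\ref{P:sub}, and $\ext(\beta,\gamma)=0$ then give
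\begin{equation}\label{Eq:dominant}
   \eu{\kappa}{\epsilon}=0\qquad\mbox{and}\qquad
   \ext(\kappa,\delta)=\ext(\delta,\epsilon)=\ext(\beta,\epsilon)=0\,.
\end{equation}

\subsection{One critical solution}

\begin{lemma}\label{L:one}
 Let $E$ be a general point of a branch divisor and $A$ a critical solution, written as in~\eqref{Eq:two}.
 \begin{enumerate}
  \item $\Hom(A,B)$ is spanned by one map $f$, and the class $[f\xi f]\in\Ext(A,B)$ is nonzero.
  \item The solution $A$ has multiplicity two.
  \item The component $\Theta$ containing $(A,B)$ dominates both $X_\beta$ and $X_\gamma$.
        Thus each of $A$ and $B$, taken by itself, is general.
 \end{enumerate}
\end{lemma}

\begin{proof}
 Let $R$ be the component containing $(E,A)$, and set $h:=\dim\Hom(A,B)\geq1$.
 Let $\delta$ be the dimension of the image of a general $f\in\Hom(A,B)$.
 The triples $(E,A,f)$ obtained in this way from general points of $R$ form a subvariety of $T_\delta$ of dimension
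 $\dim X-1+h$.
 By Lemma~\ref{L:pairs}, the closure of $Z_\delta$ has a point over $E\in X^\circ$, so
 $\dim T_\delta=\dim Z_\delta\leq\dim X$.
 Hence $h=1$, the equations~\eqref{Eq:dominant} hold, and $(E,A,f)$ is a general point of $T_\delta$.

 Write $E$ in the form~\eqref{Eq:four} with $C'=C$.
 The pairs $(K,C)$ and $(A,D)$ are general, so $\Ext(K,C)=\Ext(A,D)=0$.
 Therefore the maps
 \[
    \Ext(C,C)\ \longrightarrow\ \Ext(A,C)\ \longrightarrow\ \Ext(A,B)\ \cong\ \K\,,
 \]
 induced by $A\to C$ and $C\to B$, are both surjective.
 Their composite sends $[z]$ to $[f\xi f]$.
 The block $z$ is general and does not enter $A$, $B$, or $f$.
 This proves (1).

 The fiber $\pi^{-1}(E)$ is finite and has a one-dimensional tangent space at $A$, so its local ring there is
 $\K[t]/(t^e)$ with $e\geq2$.
 If $e\geq3$, then~\eqref{Eq:graph} has a solution $\varphi=tf+t^2f'$ modulo $t^3$.
 This gives $\partial_{A,B}(f')=f\xi f$, contrary to (1), and proves (2).

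 Since $\partial_{A,B}$ has corank one, the differential of its determinant is
 \begin{equation}\label{Eq:dtheta}
    \dd\theta(\dot A,\dot B)\ =\ [\dot Bf-f\dot A]\,,
 \end{equation}
 for a suitable identification of $\Ext(A,B)$ with $\K$.
 By (1) it is nonzero on $(0,f\xi)$ and on $(\xi f,0)$.
 So both projections of $\Theta$ are smooth at $(A,B)$, which proves (3).
\end{proof}

\subsection{Two critical solutions}

\begin{lemma}\label{L:two}
 Let $E$ be a general point of a branch divisor, let $A\neq A'$ be critical solutions in $E$, and set $B:=E/A$.
 Then $A\cap A'$ has a subrepresentation $I$ with $\eu{I}{\gamma}\leq0$ and $\Ext(I,B)\neq0$.
\end{lemma}

\begin{proof}
 The triple $(E,A,A')$ lies in some $Z_\delta$, and $\dim Z_\delta\leq\dim X$ as $E\in X^\circ$.
 Since $E$ is general in the branch divisor, the triple is a general point of an irreducible component $Y$ of the locus in
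 $Z_\delta$ where both solutions are critical, and $Y$ dominates that divisor.
 Thus $\dim Y=\dim X-1$, and $Y$ dominates the component $R$ containing $(E,A)$.
 Use the coordinates~\eqref{Eq:four} with $z=0$, and set $B':=E/A'$.
 Then $K=A\cap A'$, and
 \begin{equation}\label{Eq:blocks}
   A=\begin{pmatrix}K&u\\0&C\end{pmatrix},\quad
   B=\begin{pmatrix}C'&v\\0&D\end{pmatrix},\quad
   A'=\begin{pmatrix}K&u'\\0&C'\end{pmatrix},\quad
   B'=\begin{pmatrix}C&v'\\0&D\end{pmatrix}.
 \end{equation}
 As $Y$ is $\GL_\alpha$-stable and the stabilizer of $(A,A')$ is connected, $Y$ corresponds to an irreducible subvariety of
 the space of these block matrices, of codimension $0$ or $1$.
 \smallskip

 \noindent\emph{Step 1: $Y$ is a hypersurface, defined by a polynomial $g(K,C,C',D)$.}
 The representations $A$ and $B$ involve disjoint sets of blocks.
 If $Y=Z_\delta$, they vary independently on $Y$, and the hypersurface $\Theta$ is the product of a subvariety of
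 $X_\beta$ and one of $X_\gamma$.
 This contradicts Lemma~\ref{L:one}(3).
 So $\dim Z_\delta=\dim X$, the equations~\eqref{Eq:dominant} hold, and $Y$ is defined by an irreducible polynomial $g$ in the
 blocks.
 It divides both $\theta(A,B)$ and $\theta(A',B')$, which are nonzero polynomials because $Z_\delta$ dominates $X$.
 By~\eqref{Eq:blocks}, $g$ involves only $K,C,C',D$.
 It is a semi-invariant for $\GL_\kappa\times\GL_\delta\times\GL_\delta\times\GL_\epsilon$.
 \smallskip

 \noindent\emph{Step 2: $\Ext(K,C')=\Ext(C,D)=\Ext(C',D)=0$.}
 By Lemma~\ref{L:one}(3), $A'$ is general, so $\theta(A',\widetilde B)\neq0$ for some $\widetilde B\in X_\gamma$.
 Choose a subrepresentation $\widetilde C\subset\widetilde B$ of dimension $\delta$, with quotient $\widetilde D$.
 As $g$ divides the polynomial $\theta(A',B')$, we obtain
 \begin{equation}\label{Eq:nonzero}
    g(K_1,\widetilde C,A'/K_1,\widetilde D)\ \neq\ 0
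    \qquad\mbox{for every $K_1\subset A'$ of dimension $\kappa$.}
 \end{equation}
 Taking $K_1=K$ and comparing with $g(K,C,C',D)=0$ shows that $g$ is not a polynomial in the blocks $K$ and $C'$ alone.
 So the hypersurface $g=0$ dominates the space of pairs $(K,C')$, and $\Ext(K,C')=0$ by~\eqref{Eq:dominant}.
 The other two equations follow in the same way, with $B'$ or $B$ held fixed and the first argument of $\theta$ varied.
 \smallskip

 \noindent\emph{Step 3: For all $f_1\in\Hom(K,C')$ and $f_2\in\Hom(C,D)$, we have}
 \begin{equation}\label{Eq:dg}
    \dd g(u'f_1,0,0,0)\ =\ \dd g(0,0,0,f_2v')\ =\ 0\qquad\mbox{at }(K,C,C',D)\,.
 \end{equation}
 By Step 2, the scheme of subrepresentations of $A'$ of dimension $\kappa$ is smooth at $K$, with tangent space
 $\Hom(K,C')$.
 Let $P$ be its irreducible component through $K$, with the reduced structure.
 This is a projective variety.
 Write $K_y$ for the subrepresentation given by $y\in P$.
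 By the semi-invariance of $g$, there are line bundles $\calL$ and $\calM$ on $P$ such that, for any fixed $C_1$ and $D_1$,
 \[
    (y,y')\ \longmapsto\ g(K_y,\,C_1,\,A'/K_{y'},\,D_1)
 \]
 is a section of $\calL\boxtimes\calM$ on $P\times P$.
 They are products of powers of the determinants of the tautological subbundles and quotient bundles, respectively.
 For $(C_1,D_1)=(\widetilde C,\widetilde D)$, this section vanishes nowhere on the diagonal, by~\eqref{Eq:nonzero}.
 So $\calL\otimes\calM$ is trivial, while each of $\calL$ and $\calM$ has a nonzero section.
 The product of two such sections is a nonzero constant, and therefore $\calL$ and $\calM$ are both trivial.

 The section $y\mapsto g(K_y,C,C',D)$ of $\calL$ vanishes at $K$, so it vanishes on all of $P$.
 If $K_y$ is the graph of $\varphi\colon K\to C'$, then $K_y\cong K+u'\varphi$.
 Differentiating in the direction $f_1$ gives the first equation.
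 For the second, apply the same argument to the subrepresentations of $B'$ of dimension $\delta$, using
 $\Ext(C,D)=0$ and some $\widetilde A$ with $\theta(\widetilde A,B')\neq0$.
 Here the quotient by the graph of $\varphi\colon C\to D$ is $D-\varphi v'$.
 \smallskip

 \noindent\emph{Step 4: $\Ext(K,D)\neq0$.}
 Suppose not.
 As $\eu{\kappa}{\epsilon}=0$, we have $\Hom(K,D)=0$, so the map $f\colon A\to B$ of Lemma~\ref{L:one} sends $K$ into
 $C'$.
 We may write
 \[
   f=\begin{pmatrix}f_1&*\\0&f_2\end{pmatrix}\qquad\mbox{and}\qquad
   \xi=\xi_1+\xi_2\,,\quad
   \xi_1=\begin{pmatrix}u'&w\\0&0\end{pmatrix},\quad
   \xi_2=\begin{pmatrix}0&0\\0&v'\end{pmatrix},
 \]
 with $f_1\in\Hom(K,C')$ and $f_2\in\Hom(C,D)$.
 Consider the tangent vector
 \[
   \dot A\ =\ -\xi_1f\ =\ \begin{pmatrix}-u'f_1&*\\0&0\end{pmatrix},\qquad
   \dot B\ =\ f\xi_2\ =\ \begin{pmatrix}0&*\\0&f_2v'\end{pmatrix}.
 \]
 It preserves the block forms of $A$ and $B$ in~\eqref{Eq:blocks}, and $\dd g$ vanishes on it by~\eqref{Eq:dg}.
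 Since $g$ divides $\theta(A,B)$ and vanishes at our point, $\dd\theta(\dot A,\dot B)=0$.
 But~\eqref{Eq:dtheta} gives $\dd\theta(\dot A,\dot B)=[f\xi_2f+f\xi_1f]=[f\xi f]$, which is nonzero by
 Lemma~\ref{L:one}(1).
 \smallskip

 \noindent\emph{Step 5: Construction of $I$.}
 Starting from $K$, pass repeatedly to the kernel of a nonzero homomorphism to $C'$.
 This ends with a subrepresentation $I\subset K$ such that $\Hom(I,C')=0$ and $K/I$ is filtered by subrepresentations of $C'$.
 By Step 2, $\Ext(K/I,D)=0$.
 Hence $\Ext(K,D)$ injects into $\Ext(I,D)$, which is a quotient of $\Ext(I,B)$.
 By Step 4, $\Ext(I,B)\neq0$.
 Finally,
 \[
    \eu{I}{\gamma}\ =\ \eu{I}{C'}+\eu{K}{D}-\eu{K/I}{D}\ =\ -\dim\Ext(I,C')-\dim\Hom(K/I,D)\ \leq\ 0\,.\qedhere
 \]
\end{proof}

\subsection{Proof of Lemma~\ref{L:key}}
Set $\mu:=\mu_{r-1}$, so that $\beta=\mu+s$, with $\mu\perp s$ and $\mu\perp\gamma$.
Let $\overline\Delta$ be a branch divisor for $(s,\gamma)$.
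By Proposition~\ref{P:criterion}, it is enough to show that $\overline\Delta$ is ordinary and to construct from it an
ordinary branch divisor for $(\beta,\gamma)$.

The pairs $(E,M)\in W_{\mu,\,s+\gamma}$ with $E/M\in\overline\Delta$ form an irreducible hypersurface.
Take a general point of it, so that $(M,E/M)$ is general in $X_\mu\times\overline\Delta$.
Let $S\subset E/M$ be a critical solution with quotient $B$.
By Lemma~\ref{L:one}(3), each of $S$ and $B$ is general.
So $S$ is stable, $M\perp S$, and $M\perp B$.
It follows that $M\perp E/M$, and $W_{\mu,\,s+\gamma}\to X_\alpha$ is \'etale at $(E,M)$.
Thus $E$ is a general point of an irreducible hypersurface $\Delta\subset X_\alpha$.

The preimage $A\subset E$ of $S$ is a critical solution for $(\beta,\gamma)$, since $\Hom(S,B)\subset\Hom(A,B)$.
So $\Delta$ is a branch divisor.
In the same way, any other critical solution in $E/M$ would give another one in $E$.
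By Lemma~\ref{L:one}(2), both $\Delta$ and $\overline\Delta$ will be ordinary once we show that $A$ is the only critical
solution in $E$.

Suppose that $A'\neq A$ is another.
By Lemma~\ref{L:one}(3), each of $A$ and $A'$ is general, so both are semistable and their factors have the same list of
dimensions.
Let $I\subset A\cap A'$ be given by Lemma~\ref{L:two}.
Semistability forces $\eu{I}{\gamma}=0$, so $I$ is a subobject of both $A$ and $A'$.
It does not lie in $M$, because $\Ext(I,B)\neq0$ and $\Ext(M,B)=0$.
Replace $I$ by a subobject of $I$ that is minimal among those not lying in $M$.
Then $I\cap M$ is the unique maximal proper subobject of $I$, with quotient $S$, and $I+M=A$.

We claim that every factor $T$ of $A/I$ is real.
Such a $T$ is a factor of $M$, so it is not isomorphic to $S$, and $\Hom(I,T)=0$.
As $A$ is general, Proposition~\ref{P:sub} gives
\[
    0\ \leq\ \eu{I}{A/I}\ =\ -\sum_T\dim\Ext(I,T)\,,
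\]
where the sum is over the factors of $A/I$ with multiplicity.
So $\Ext(I,T)=0$ for each $T$.
If $T$ is imaginary, it occurs only once in $M$, by Lemma~\ref{L:sequence}.
It occurs in $M/(I\cap M)\cong A/I$, so it is not a factor of $I\cap M$.
Both outer terms of the exact sequence
\[
    \Hom(I\cap M,T)\ \longrightarrow\ \Ext(S,T)\ \longrightarrow\ \Ext(I,T)
\]
then vanish.
But $\eu{S}{T}<0$ by Lemma~\ref{L:star}, and this contradiction proves the claim.

The factors of $A'/I$ have the same dimensions as those of $A/I$.
Being real, they are isomorphic to factors of $M$, and so they have no nonzero maps to $B$.
The natural map $A'/I\to E/A=B$ is therefore zero, and $A'=A$.
This contradiction proves Lemma~\ref{L:key}, and with it Theorem~\ref{T:main}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
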